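# Limit shapes of random reduced words for vexillary permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a system of particles which is carried from one prescribed order to another by swaps of neighbours, with all shortest histories equally likely. Such a history is a uniformly random reduced word of a permutation. We prove that for every convergent sequence of vexillary permutations the rescaled particle trajectories have a deterministic limit law. This law depends only on the limit permuton, and deviations from it have probability at most $e^{-cn^2}$. The result settles the existence part of a problem raised by Dauvergne, and it covers exclusion systems with any number of classes. The proof uses a new Greene-type theorem which reads the positions of the particles directly from the Edelman–Greene tableau.

## 1. Introduction

### 1.1. Many classes of particles with the uniform distribution over histories

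#### 1.1.1. The setup

Let $w\in\mathfrak S_n$. Particles labelled by $[n]=\{1,\dots,n\}$ occupy the nodes $[n]$. The particle $p$ starts at the node $p$ and has to finish at the node $w(p)$. In each step two neighbours which are in the wrong order swap. A swap at the nodes $x,x+1$ is recorded by the *letter* $x$. Every history has $\ell(w)$ steps, one for each inversion, and the histories are the *reduced words* of $w$. We choose one of them uniformly at random.

For example, split the particles into consecutive blocks, or *classes*, and let $w$ reverse the order of the blocks while keeping the order inside each block. We get the totally asymmetric exclusion process with several classes and the uniform distribution over histories. Maślanka and Śniady [MŚ22] treated three classes, the middle one being a single particle, and proved that this particle follows a random arc of an ellipse. We are interested in the case when all classes may be large and their number is arbitrary.

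#### 1.1.2. Why vexillary permutations?

A permutation is *vexillary* if it avoids the pattern $2143$. This class contains the above block permutations, the Grassmannian and dominant permutations, and the reverse permutation. It is the class for which the Edelman–Greene correspondence is a bijection between the reduced words and the standard Young tableaux of a single shape [Sta84, EG87]. Thus the reduced words are easy to sample, but the bijection hides the trajectories.

#### 1.1.3. The asymptotic setup

A *permuton* is a probability measure on $[0,1]^2$ with uniform marginals. We write $w_n\to\mu$ if the empirical measure of the points $(p/n,w_n(p)/n)$ converges weakly to $\mu$. The size $n$ may run over any infinite set of integers. We assume that $\mu$ is not supported on the diagonal, so that $\ell=\ell(w_n)\ge cn^2$.

The *trajectory* of a particle is the piecewise linear function on $[0,1]$ whose value at $k/\ell$ is its position after $k$ steps, divided by $n$. Let $\Xi_n$ be the empirical measure of the $n$ trajectories. It is a random probability measure on $C[0,1]$. We denote the Lévy–Prokhorov distance by $d$.

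#### 1.1.4. The main result 1: the limit shape

**Theorem 1.1.** *Let $w_n\to\mu$ be vexillary permutations as above. There is a probability measure $\Xi_\mu$ on $C[0,1]$, depending only on $\mu$, with the following property. For each $\varepsilon>0$ there is $c>0$ such that*
$$\mathbb P\big(d(\Xi_n,\Xi_\mu)>\varepsilon\big)\le e^{-cn^2}\qquad\text{for all large }n.$$

*Moreover, let $X$ have the law $\Xi_\mu$, and let $q_t(a,\cdot)$ be the quantile function of $X_t$ given $X_0=a$. Then $(X_t)$ has the same finite-dimensional distributions as $(q_t(A,\Psi))$, where $A$ and $\Psi$ are independent and uniform on $[0,1]$.*

In the language of [MŚ22], a typical particle picks a uniformly random longitude $\Psi$ and follows the corresponding meridian out of its starting point. The proof is completed in Section 9, and $\Xi_\mu$ is characterized in Section 2.1.

### 1.2. Random sorting networks and other earlier work

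Reduced words of the reverse permutation are called *sorting networks*. Angel, Holroyd, Romik and Virág [AHRV07] conjectured that their trajectories converge to random sine curves. This was proved by Dauvergne [Dau22], building on [ADHV19, GR19, DV20]. He proposed the vexillary case as a next problem and pointed out that the existing proofs do not adapt to it directly. They use a stationarity in time which is special to the reverse permutation.

For $321$-avoiding permutations the reduced words are Young tableaux in disguise, and the question becomes that of limit shapes of tableaux [Bia98, PR07, Sun18, Gor20]. Limit shapes are also known for $132$-avoiding sorting networks [LPS20] and for relaxed sorting networks [KV22]. To our knowledge, Theorem 1.1 is new already for three classes of comparable sizes.

### 1.3. The main result 2: reading the particles from a tableau

Consider a sorting network and its Edelman–Greene recording tableau, which has the staircase shape $(n-1,\dots,1)$. We identify the cell in column $i$ and row $n+1-j$ with the interval $[i,j]$, where $1\le i<j\le n$. Let $\beta=(\beta_1,\dots,\beta_m)$ be the cells of the $m$ largest entries, starting from the largest. We call such a sequence a *peeling*. Each interval in it comes after all the intervals which it contains.

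For $Y\subseteq[n]$ let $B_\beta(Y)$ be the largest number of terms of $\beta$ which can be covered by subsequences $C_q$, $q\in Y$, where the right ends along $C_q$ weakly decrease and are at most $q$. Symmetrically, define $B^*_\beta(X)$ using subsequences $C_p^*$, $p\in X$, whose left ends weakly increase and are at least $p$. Put
$$\operatorname{inv}(X,Y)=\#\{(p,q)\in X\times Y:p<q\}.$$

**Theorem 1.2.** *For all $X,Y\subseteq[n]$,*
$$B^*_\beta(X)+B_\beta(Y)\le m+\operatorname{inv}(X,Y).\tag{1.1}$$
*For each $b$ there is exactly one $b$-element set $I_b$ such that equality holds for $X=I_b^c$, $Y=I_b$. It is the set of the final positions of the particles which occupy the nodes $1,\dots,b$ just before the last $m$ swaps.*

### 1.4. The content of the paper

Section 2 characterizes the limit and outlines the proof. Section 3 collects the tools. Section 4 constructs the entropy of a permuton, and Section 5 proves Theorem 1.2. Section 6 compares two random tableaux of the same shape. Section 7 studies neighbouring particles. Sections 8 and 9 prove uniqueness of the limit and Theorem 1.1.

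## 2. The limit shape

### 2.1. Entropy and optimal flows

If $u\in\mathfrak S_n$ has $R(u)$ reduced words, put $V(u,s)=R(u)\,s^{\ell(u)}/\ell(u)!$.

**Proposition 2.1.** *For each permuton $\mu$ and each $t>0$ there is a number $\Phi(\mu,t)$ such that $n^{-2}\log V(u_n,tn)\to\Phi(\mu,t)$ whenever $u_n\to\mu$.*

A *flow over $\mu$* is the law of a random continuous path $(X_t)_{t\in[0,1]}$ such that:

- each $X_t$ is uniform on $[0,1]$, and $(X_0,X_1)$ has the law $\mu$;
- the difference of two independent copies of $X$ almost surely changes sign at most once.

Let $\mu_{s,t}$ be the law of $(X_s,X_t)$. The flow is *optimal* if for all $0=t_0<\dots<t_J=1$
$$\sum_j\Phi(\mu_{t_{j-1},t_j},\,t_j-t_{j-1})\ge\Phi(\mu,1).\tag{2.1}$$

**Theorem 2.2.** *If $\mu$ is as in Theorem 1.1, there is at most one optimal flow over $\mu$.*

We will see that such a flow exists and is the measure $\Xi_\mu$.

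### 2.2. Sketch of the proof

Two optimal flows give two sets of tableaux of the same shape, each of probability $e^{-o(n^2)}$. By convexity, these sets contain two tableaux which are locally almost translates of each other. Such tableaux have almost the same functions $B_\beta$, so Theorem 1.2 ties the two flows together.

One ambiguity remains. Take a reduced word which exchanges two blocks of $k$ particles, and delete the $k$ occurrences of the middle letter. The result is a reduced word which reverses each block. Few letters have changed, yet the trajectories are entirely different. In the second word, particles which are due to swap travel side by side for a long time. We exclude this behaviour in Section 7 by counting non-reduced words.

### 2.3. Borrowed ideas

Continuous time is used as in [GR19, ADHV19], and flows are permuton processes in the sense of [RVV19]. The tiling in Section 4 follows the patching method of [CKP01]. Theorem 1.2 is modelled on the duality between chains and antichains [Gre74, Fra80], and was suggested by the embedding of staircases into rectangles [PW11]. Height functions for unions of monotone subsequences appear in [Sjö23]. A maximum formula is combined with log-concavity, for random hives, in [NST24]. The flips in Section 7 are those of subword complexes [KM04]. The last step of Section 9 is a continuous form of strong separation [LZ98].

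### 2.4. What remains open

We do not obtain a closed formula for $\Xi_\mu$. In particular, we do not reprove the formulas for the ellipses of [MŚ22] or the sine curves of [Dau22]. We also do not know whether Theorem 2.2 holds for all permutons.

## 3. Preliminaries

We write $\omega(\delta)$ for a quantity which does not depend on $n$ and tends to $0$ with $\delta$. Estimates are meant for large $n$, and we pass to subsequences freely. We use the Brunn–Minkowski inequality with its equality case, and the Prékopa–Leindler inequality [Gar02].

### 3.1. Timed words

A *timed word* on $[0,s]$ is a finite subset of $[n-1]\times[0,s]$ with distinct second coordinates. Its points are *letters*, each with a *level* and a *time*. By default $s=n$. Lebesgue measure on the times defines a measure $\operatorname{vol}$, which equals $e^{(n-1)s}$ times the law of the unit Poisson process.

The words with $k$ letters have volume at most $n^{2k}/k!$. Hence
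$$\operatorname{vol}\{\text{words with at most }\delta n^2\text{ letters}\}\le e^{\omega(\delta)n^2}.\tag{3.1}$$
The timed reduced words of $u$ have volume $V(u,s)$. A uniformly random one is a uniform reduced word with independent, uniform, sorted times. Odd–even transposition sort gives a reduced word made of $n$ layers of commuting letters, so $1\le V(u,n)\le e^{n^2}$.

A letter is *$(L,\alpha)$-crowded* if there is another letter within $L$ levels and within time $\alpha$.

**Lemma 3.1.** *For all $L,\varepsilon>0$ there is $\alpha>0$ such that the words with at least $\varepsilon n^2$ $(L,\alpha)$-crowded letters have volume at most $e^{-n^2}$.*

*Proof.* We may take $L$ to be an integer. Use four shifted tilings by boxes of size $2L\times2\alpha$, so that each crowded letter shares a box with another letter in one of them. If $Z$ is the Poisson number of letters in a box, then $\mathbb E\exp(\gamma Z1_{Z\ge2})\le1+C(\gamma,L)\alpha^2$. A tiling has $O(n^2/\alpha)$ boxes, and they are independent. Apply Markov's inequality, taking first $\gamma$ large and then $\alpha$ small. ∎

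An arbitrary word acts on the particles if we ignore each letter whose two particles have already swapped. The resulting permutation is its *Demazure product*.

### 3.2. Tableaux

Let $\beta$ be a peeling. Its first term is of the form $[x,x+1]$, and we say that $\beta$ *emits* $x$. Delete this term and call it the *hole*. Read the other terms in order. Whenever a term is the hole extended by one unit to the left or right, exchange it with the hole. This is a jeu de taquin *slide*, and its result is a peeling $\partial\beta$. Since promotion is a bijection, every peeling arises by slides from a peeling of the whole staircase.

**Fact 3.2** ([Sta84, EG87]).

(a) *All reduced words of a vexillary permutation $w$ have the same Edelman–Greene insertion tableau. Denote its shape by $\lambda$. The recording tableau is a bijection from these words to the standard tableaux of shape $\lambda$.*

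(b) *If $\beta$ comes from the recording tableau of a sorting network, then $\beta,\partial\beta,\partial^2\beta,\dots$ emit the letters of the network, starting from the last one.*

**Fact 3.3** ([RTY18, Sections 1 and 5]). *For $w$ and $\lambda$ as above, the number of words of length $k$ with Demazure product $w$ equals the number of standard set-valued tableaux of shape $\lambda$ with entries $1,\dots,k$.*

Let $\mathcal O$ be the polytope of fillings $T\colon\lambda\to[0,n]$ which weakly increase along rows and columns. Replace the entry $k$ of the recording tableau by the time of the $k$-th letter. This identifies the timed reduced words of $w$ with $\mathcal O$ and preserves volume.

For an edge $e$ joining two adjacent cells, the *gap* $g_e(T)\ge0$ is the difference of their entries. Telescoping gives
$$\sum_e g_e(T)\le2n^2.\tag{3.2}$$
We can also view $T$ itself as a timed word, with the rows as levels. So Lemma 3.1 applies to tableaux too.

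### 3.3. Negligible and substantial events

A sequence of events is *negligible* if its probabilities are at most $e^{-cn^2}$ for some $c>0$. It is *substantial* if they are at least $e^{-o(n^2)}$. A sequence which is not negligible is substantial along a subsequence.

By the pigeonhole principle and a diagonal argument, we can *shrink* a substantial event to a smaller substantial event so as to:

- avoid countably many negligible events, each for large $n$;
- fix the value of a statistic which takes $e^{o(n^2)}$ values;
- make countably many statistics with values in compact metric spaces converge uniformly on the event.

We may also take the event to be compact. From Section 6 on, $w=w_n$ is vexillary with $\ell\ge cn^2$, and substantial sets of words or tableaux are always shrunk so that the following hold.

**(T1)** For all $L,\varepsilon$ there is $\alpha$ such that fewer than $\varepsilon n^2$ letters are $(L,\alpha)$-crowded. In particular, tableaux have few small gaps.

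**(T2)** The $k$-th smallest time is $nk/\ell+o(n)$, uniformly in $k$.

This is possible by Lemma 3.1 and the Dvoretzky–Kiefer–Wolfowitz inequality.

A statistic is *concentrated* if, for each $\varepsilon$, a deviation by $\varepsilon n^2$ from its median is negligible. To prove this, it suffices to find in any two substantial sets, along a subsequence, points where its values differ by $o(n^2)$.

## 4. The entropy of a permuton. Proof of Proposition 2.1

### 4.1. Heights

For an arbitrary word, the *height* $h_a(x)$ is the number of particles $p\le a$ at the nodes greater than $x$. Here $0\le x\le n$, and the *decrements* $h_a(x-1)-h_a(x)$ are $0$ or $1$. The letter $x$ acts by
$$h_a(x)\leftarrow\min\big(h_a(x-1),\,h_a(x+1)+1\big).\tag{4.1}$$
If all final heights of a word are at least those of $u$, then the word contains a reduced word of $u$. This follows from the rank criterion and the subword property of the Bruhat order [BB05, Chapter 2].

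**Lemma 4.1.** *Let $\mathcal A$ be a set of timed words with at most $\ell(u)+\delta n^2$ letters, whose final heights are at least those of $u$ minus $\delta n$. Then $\operatorname{vol}\mathcal A\le e^{\omega(\delta)n^2}V(u,n)$.*

*Proof.* Let $k=\lceil\delta n\rceil$ and append the word $(1,2,\dots,n-1)^k(n-1,\dots,1)^k$. By (4.1) it turns $h_a(x)$ into $\min(h_a(x)+k,a,n-x)$, which is at least the height of $u$.

Up to commutations, the appended word has at most $6n$ layers. Give each layer a time slot of length $\delta/6$. The extended words then have volume at least $(\delta/6)^{2kn}\operatorname{vol}\mathcal A$. Each consists of a reduced word of $u$ on $[0,(1+\delta)n]$ and $O(\delta n^2)$ other letters. Now use (3.1). ∎

### 4.2. Proof of Proposition 2.1

Since $\ell(u_n)/n^2$ converges to a limit determined by $\mu$, we may take $t=1$. Suppose that $u_n\to\mu$ and $n^{-2}\log V(u_n,n)\to\varphi$, and let $U_N\to\mu$. It suffices to show that $\liminf N^{-2}\log V(U_N,N)\ge\varphi$. Fix a small $\kappa>0$.

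**Step 1: limit profiles.** Shrink the set of timed reduced words of $u_n$ to a set $\mathcal A_n$ on which the measures $n^{-2}\sum\delta_{(x/n,s/n)}$, summed over the letters, converge to a measure $\rho$. We have $\operatorname{vol}\mathcal A_n\ge e^{-o(n^2)}$. By Stirling's formula, for every partition of $[0,1]^2$ into equal squares $B$,
$$\sum_B\rho(B)\Big(1-\log\frac{\rho(B)}{|B|}\Big)\ge0 .$$
Hence $\rho$ has a density with $\int\rho\log\rho<\infty$.

It follows that short time intervals contain few letters. The rescaled heights $n^{-1}h_a(xn,sn)$ are Lipschitz in $x$ and monotone in the time $s$, so they are asymptotically equicontinuous. Shrink so that they converge uniformly for each $a=\lfloor i\kappa n\rfloor$, $i\le1/\kappa$.

Below, $h$ is any one of these finitely many limits, and all choices are made for them simultaneously. We have $-1\le\partial_xh\le0$ and $0\le\partial_sh\le\rho$. Being monotone in each variable, $h$ is differentiable almost everywhere [CC87].

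**Step 2: choice of scales.** Extend $h$ to the plane by clamping the coordinates, and extend $\rho$ by zero. Let $\bar h,\bar\rho$ be their mollifications and put $\Lambda=1+\bar\rho$. By Jensen's inequality, $\Lambda\log\Lambda$ is uniformly integrable over all mollifications. So we can choose $\theta>0$ such that
$$\int_E\frac\Lambda\kappa\log\frac\Lambda\kappa\le\kappa\qquad\text{whenever }|E|\le10\theta.\tag{4.2}$$
Put $\eta=\kappa\theta$. Fix the mollification so that $|\bar h-h|\le\kappa$ everywhere and $|\nabla\bar h-\nabla h|\le\eta$ outside a set of area $\theta$.

Cut $[0,1]^2$ into $k^2$ equal squares. Call a square *good* if it contains a point $z$ such that, throughout the square, $h$ is within $\eta/k$ of its tangent plane at $z$ and $|\nabla\bar h-\nabla h(z)|\le2\eta$. Take $k$ so large that the other squares have total area at most $2\theta$, and $\Lambda$ varies by a factor of at most $2$ on each square. Shrink $\mathcal A_n$ so that the number of letters in each square is constant. Finally fix a large $n$, put $L=n/k$, and let $N\to\infty$.

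**Step 3: the large words.** At the scale $N$, fill each square with $(N/n)^2$ *tiles* of side $L$. In each tile place the part of an arbitrary word of $\mathcal A_n$ which lies in the corresponding square. The words obtained have $(N/n)^2\ell(u_n)$ letters, and their total volume is at least $(\operatorname{vol}\mathcal A_n)^{(N/n)^2}$. Rounding leaves strips of relative area $o(1)$, which we treat like the squares that are not good.

Let $\chi$ be a $[0,1]$-valued function with Lipschitz constant $O(1/(\theta L))$. It vanishes outside the good squares and on the boundaries of the tiles. In good squares it equals $1$ at distance at least $\theta L$ from these boundaries. The *seam* $\{\chi<1\}$ has relative area at most $10\theta$.

On each level, cut the seam into time windows of length between $\kappa/(4\Lambda)$ and $\kappa/\Lambda$. Put one extra letter anywhere in each window. By (4.2) there are $O(\kappa N^2)$ extra letters, and they contribute a factor of at least $e^{-O(\kappa)N^2}$ to the volume. Forgetting which letters are extra costs a factor $e^{-\omega(\kappa)N^2}$.

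**Step 4: their heights.** Put $H_0(x,s)=N\bar h(x/N,s/N)$. In a tile of a good square, let $H_1$ be the height of the word used there, shifted by a constant so that $|H_1-H_0|=O(\eta L)$. Define
$$H=H_0+\chi\,(H_1-H_0).$$
The decrements of $H$ lie within $O(\kappa)$ of $[0,1]$. Between the letters at level $x$, the function $H(x,\cdot)$ is constant outside the seam and varies at rate $O(\Lambda)$ inside it.

Let $H^*(x,s)$ be the value of $H(x,\cdot)$ just after the last letter at level $x$ up to time $s$, or at time $0$ if there is none. For $x=0,N$ put $H^*=H$. Thanks to the extra letters, $|H^*-H|=O(\kappa)$. Hence, for suitable constants $C,C'$, the function
$$\frac{H^*(x,s)-C\kappa x}{1+2C\kappa}-C'\kappa N$$
has decrements in $[0,1]$. It lies below the true height of the large word at $s=0$ and at $x=0,N$. At the other levels it changes only at letters. By (4.1) it stays below the true height forever.

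Heights are $1$-Lipschitz in $a$, so all final heights are at least those of $U_N$ minus $O(\kappa N)$. Lemma 4.1 gives
$$\liminf_N N^{-2}\log V(U_N,N)\ge n^{-2}\log\operatorname{vol}\mathcal A_n-\omega(\kappa).$$
Let $n\to\infty$ and then $\kappa\to0$. ∎

## 5. Sliding paths and particles. Proof of Theorem 1.2

### 5.1. Three descriptions of $B_\beta$

For $Y\subseteq[n]$ put $r_Y(j)=|Y\cap[j,n]|$, and write $Y\succeq Y'$ if $r_Y\ge r_{Y'}$. The maximum and minimum of $r_Y,r_{Y'}$ define sets $Y\vee Y'$ and $Y\wedge Y'$. Let $j_s$ be the right end of $\beta_s$. A subsequence is *rising* if its right ends strictly increase.

**Lemma 5.1.** *For a set $U$ of terms of $\beta$ the following are equivalent.*

(a) *$U$ is covered by subsequences $C_q$, $q\in Y$, as in the definition of $B_\beta(Y)$.*

(b) *For each $j$, every rising subsequence in $U$ with right ends at least $j$ has at most $r_Y(j)$ terms.*

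(c) *There are sets $Y=J_0\succeq J_1\succeq\dots\succeq J_m$ such that $j_s\in J_s$ whenever $\beta_s\in U$.*

*Proof.* A rising subsequence meets each $C_q$ at most once, so (a) implies (b).

Given (b), define $r_{J_s}(j)$ as the maximal length of a rising subsequence in $U$ with indices at least $s$ and right ends at least $j$. Its decrements in $j$ are $0$ or $1$. If $\beta_s\in U$, the decrement at $j_s$ is $1$, since $\beta_s$ can be prepended. This gives (c).

Given (c), assign $\beta_s$ to the $k$-th largest element of $Y$ when $j_s$ is the $k$-th largest element of $J_s$. This gives (a). ∎

The number $\sum_s\big(r_{J_s}(j_s)-r_{J_s}(j_s+1)\big)$ of terms covered in (c) is linear in the functions $r_{J_s}$. Taking maxima and minima of two optimal systems, we get
$$B_\beta(Y\vee Y')+B_\beta(Y\wedge Y')\ge B_\beta(Y)+B_\beta(Y').\tag{5.1}$$

### 5.2. The effect of a slide

The function $B$ and Lemma 5.1 make sense for any sequence of right ends.

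**Lemma 5.2.** *Suppose that $j+1\in J_s$ and $j\notin J_s$. Suppose also that each initial segment of $j_{s+1},j_{s+2},\dots$ contains $j$ at least as often as $j+1$. Then we can replace $j+1$ by $j$ in $J_s$, and modify the later sets, without decreasing the number of covered terms after $s$.*

*Proof.* Let $[s,s']$ be the maximal interval of indices $k$ on which $r_{J_k}(j+1)$ is constant. By monotonicity, all these $J_k$ contain $j+1$ and not $j$. Make the replacement in all of them. The system stays monotone. In $(s,s']$ we gain the terms with right end $j$ and lose those with right end $j+1$. ∎

Let $\beta$ emit $x$, let $\beta^-$ be $\beta$ without its first term, and let $\tau_x$ be the transposition of $x$ and $x+1$.

**Lemma 5.3.**

(a) *$B_{\partial\beta}(Y)\ge B_{\beta^-}(Y)$ for all $Y$.*

(b) *If $x\notin Y$ and $x+1\in Y$, then $B_{\beta^-}(\tau_xY)\ge B_{\beta^-}(Y)$.*

*Proof.* (a) Perform the exchanges of the slide one at a time. A right end changes only when the hole is $[i,j]$ and the current term is $\beta_s=[i,j+1]$. At that moment, the later terms with right end $j+1$ have the form $[i',j+1]$ with $i'<i$. Each is preceded by $[i',j]$, which also comes after $\beta_s$. The change of $j_s$ from $j+1$ to $j$ can uncover this term only if $j+1\in J_s$ and $j\notin J_s$. In that case apply Lemma 5.2.

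(b) In $\beta^-$ each $[i,x+1]$ is preceded by $[i,x]$. Apply Lemma 5.2 to the initial set. ∎

### 5.3. Proof of Theorem 1.2

If $C^*_p$ and $C_q$ share a term, then $p<q$. They cannot share two terms, because the later one would be contained in the earlier one. This proves (1.1). Call $I$ *tight* if equality holds for $(I^c,I)$. For optimal coverings of a tight set, every pair $p<q$ with $p\notin I$, $q\in I$ does share a term.

Let $I$ be tight for $\beta$, and suppose that we do not have both $x\in I$ and $x+1\notin I$. We claim that
$$B_{\partial\beta}(\tau_xI)\ge B_\beta(I)-1_{x+1\in I}.$$
If $x+1\in I$, deleting $\beta_1$ loses at most one term, and Lemma 5.3 applies. If $x+1\notin I$, then $\tau_xI=I$. In this case no $C_q$ of an optimal covering contains $\beta_1$, for such a $C_q$ would have $q>x+1$ and would miss $C^*_{x+1}$. So Lemma 5.3(a) proves the claim.

The reflection $p\mapsto n+1-p$ gives
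$$B^*_{\partial\beta}(\tau_xI^c)\ge B^*_\beta(I^c)-1_{x\notin I}.$$
The two indicators add up to $1+\operatorname{inv}(I^c,I)-\operatorname{inv}(\tau_xI^c,\tau_xI)$. Hence $\tau_xI$ is tight for $\partial\beta$.

Now obtain $\beta$ by slides from a peeling of the whole staircase. For that peeling $\{n-b+1,\dots,n\}$ is tight: take for $C_q$ all cells with right end $q$, and for $C_p^*$ all cells with left end $p$. The emitted letters form a reduced word of the reverse permutation, so they move this set only downwards, and finally to $[b]$. The excluded case never occurs, and the set stays tight.

Thus, if the successive slides of $\beta$ emit $x_1,\dots,x_m$, then $\tau_{x_1}\cdots\tau_{x_m}[b]$ is tight for $\beta$. By Fact 3.2(b) this is the set $I_b$.

Finally, if $|I|=|I'|$ and $f=1_{I'}-1_I$, then
$$\operatorname{inv}(I^c,I')+\operatorname{inv}(I'^c,I)-\operatorname{inv}(I^c,I)-\operatorname{inv}(I'^c,I')=\sum_{p<q}f(p)f(q)=-|I\setminus I'|.\tag{5.2}$$
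If both sets are tight, the left side is nonnegative by (1.1). So $I=I'$. ∎

## 6. Two random tableaux of the same shape

The main result of this section is the following. Distances between cells are $\ell^1$ distances.

**Proposition 6.1.** *Any two substantial sets $\mathcal A,\mathcal A'\subseteq\mathcal O$ contain, along a subsequence, tableaux $T,T'$ such that:*

(a) *$\sum_e\min(1,|g_e(T)-g_e(T')|)=o(n^2)$;*

(b) *for each $\eta>0$, outside a set of at most $\eta n^2$ cells, $D=T-T'$ is $\eta$-Lipschitz and $|D|\le\eta n$.*

The proof is given in Section 6.3, and two consequences follow it. Let $\phi(g)=g/(1+g)$ and $S(T)=\sum_e\phi(g_e(T))$. Note that $S$ is concave.

### 6.1. Concentration of the gaps

**Lemma 6.2.** *The statistic $S$ is concentrated.*

*Proof.* By symmetry it suffices to treat the sum over horizontal edges. Fix substantial sets $\mathcal A,\mathcal A'$ and $\varepsilon>0$.

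A *block* is a translate of $[1,L]^2$ which lies in $\lambda$ together with its *frame* $[0,L+1]^2\setminus[1,L]^2$. We use these local coordinates, with the row first. The *marked gap* of a block is $T(0,L)-T(0,L-1)$. For frame entries $f$, let $K(f)$ be the polytope of admissible fillings of the block. Call $f$ *regular* if
$$f(1,0)\le f(0,L-1),\qquad f(0,L)\le f(L+1,L-1),\tag{6.1}$$
the oscillation of $f$ is at most $M$, and $\operatorname{vol}K(f)\ge1/M$.

Choose $\alpha$ so that fewer than $\varepsilon n^2$ gaps are below $\alpha$. Each inequality in (6.1) compares one gap with a sum of at least $L-1$ consecutive gaps. It fails only if that gap exceeds $\alpha(L-1)/2$ or half of the others are below $\alpha$. So by (3.2) and (T1) we can choose $L$, and then $M$, so that only $O(\varepsilon n^2)$ frames are irregular.

Let $y_1,y_2$ be the entries at $(1,L-1)$ and $(1,L)$. By (6.1), the minima of $y_1$, $y_2$ and $y_2-y_1$ over $K(f)$ are $f(0,L-1)$, $f(0,L)$ and $0$. So the marked gap equals $\min y_2-\min y_1-\min(y_2-y_1)$, which is unchanged when the polytope is translated.

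Regular frames form a compact set modulo constants. The equality case of the Brunn–Minkowski inequality therefore gives $c>0$ such that
$$\operatorname{vol}K\big(\tfrac{f+f'}2\big)\ge e^{c}\sqrt{\operatorname{vol}K(f)\operatorname{vol}K(f')}\tag{6.2}$$
for regular $f,f'$ whose marked gaps differ by at least $\varepsilon$. Without the factor $e^c$ this holds for all frames.

Divide the blocks into classes by their position modulo $L+2$. Shrink $\mathcal A$ and $\mathcal A'$ so that, for each class, two statistics are constant up to $o(n^2)$ on each set: the number of irregular frames, and the sum of $\phi$ over the marked gaps.

Fix a class and integrate out its blocks. The density of the remaining entries is proportional to $\prod\operatorname{vol}K(f)$ on a convex set. Suppose that every pair in $\mathcal A\times\mathcal A'$ has at least $k$ blocks to which (6.2) applies. Then the Prékopa–Leindler inequality gives $1\ge e^{ck}\sqrt{\mathbb P(\mathcal A)\mathbb P(\mathcal A')}$. So some pair has only $o(n^2)$ such blocks.

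For this pair, the two class sums differ by at most $\varepsilon$ per block, plus the number of irregular frames, plus $o(n^2)$. By the shrinking, the same holds for every pair. Summing over the classes, and noting that only $O(Ln)$ horizontal edges are unmarked, we get a difference of $O(\varepsilon n^2)$. ∎

### 6.2. Large gaps

**Lemma 6.3.** *Let $M_n\to\infty$. If the measures $n^{-2}\sum_e(g_e-M_n)_+\,\delta_{e/n}$ converge to $\sigma$ uniformly on a substantial set, then $\sigma$ is singular with respect to area.*

*Proof.* We may assume that $\lambda/n$ converges. By (3.2), the integers $k_e=\lfloor(g_e-M_n)_+\rfloor$ are nonzero on $o(n^2)$ edges and have sum at most $2n^2$. There are $e^{o(n^2)}$ such vectors, so we may fix one. By Lemma 6.2 there is a substantial convex set
$$\mathcal C=\{T:\ g_e(T)\ge k_e\text{ for all }e,\quad S(T)\ge\operatorname{med}S-o(n^2)\}.$$

Fix a small $\delta$, and let $\lambda^\circ$ be $\lambda$ without its first $\delta n$ rows and columns. For each integer vector $v\in[0,\delta n]^2$ choose any $T_v\in\mathcal C$. On $\lambda^\circ$ put
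$$\bar T(c)=\delta n+(1-\delta)\operatorname{average}_v T_v(c-v).$$
Fill the rest of $\lambda$ increasingly with numbers from $[0,\delta n]$.

By (3.1), forgetting $O(\delta n^2)$ entries reduces the volume of $\mathcal C$ by at most a factor $e^{\omega(\delta)n^2}$. The fillings of the rest have volume at least $(\delta/2)^{2\delta n^2}$. By the Brunn–Minkowski inequality, the tableaux $\bar T$ form a set of probability at least $e^{-\omega(\delta)n^2}$.

Write $g_e(T_v)=g^0_e(T_v)+k_e$, and use a bar for the average of the translates. In $\lambda^\circ$ the gaps of $\bar T$ are $(1-\delta)(\bar g^0_e+\bar k_e)$. Concavity gives
$$\sum\phi(\bar g_e^0)\ge\operatorname{med}S-O(\delta n^2).$$

Suppose that $\sigma$ is not singular. By Lebesgue's differentiation theorem, $\bar k_e\ge c$ on at least $cn^2$ edges, with $c>0$ independent of small $\delta$. By (3.2), $\bar g^0_e\le4/c$ on half of these edges. Hence
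$$S(\bar T)\ge\operatorname{med}S+c'n^2-O(\delta n^2),$$
with $c'>0$ independent of $\delta$. For small $\delta$ this contradicts Lemma 6.2. ∎

### 6.3. Proof of Proposition 6.1

Extend the tableaux by the value $n$ outside $\lambda$ and rescale them. Bounded monotone functions on $[0,1]^2$ form a compact subset of $L^1$, so we may assume that each of $\mathcal A,\mathcal A'$ converges to a single function.

By the four functions theorem [KR80],
$$\operatorname{vol}(\mathcal A\vee\mathcal A')\operatorname{vol}(\mathcal A\wedge\mathcal A')\ge\operatorname{vol}\mathcal A\operatorname{vol}\mathcal A',$$
where $\vee,\wedge$ denote entrywise maxima and minima. So $\mathcal A\vee\mathcal A'$ is substantial. By (T2) there is a pair for which $T$, $T'$ and $T\vee T'$ all have the sum of entries $\ell n/2+o(n^3)$. Thus the two limits coincide, and
$$\sum_c|D(c)|=o(n^3)\quad\text{for all pairs.}\tag{6.3}$$

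Shrink so that, for each integer $M$, the measures $n^{-2}\sum(g_e-M)_+\delta_{e/n}$ converge on $\mathcal A$ and on $\mathcal A'$. As $M\to\infty$ their limits decrease to measures $\sigma,\sigma'$. These are singular, by Lemma 6.3 with a slowly growing $M_n$.

The set $(\mathcal A+\mathcal A')/2$ is substantial by the Brunn–Minkowski inequality. By Lemma 6.2 we can choose $T,T'$ such that $S(T)$, $S(T')$ and $S(\frac{T+T'}2)$ agree up to $o(n^2)$. Strict concavity of $\phi$ and (3.2) give (a).

By (a), every limit of the measures $n^{-2}\sum_e|\nabla_eD|\,\delta_{e/n}$ is at most $\sigma+\sigma'$. Take a compact set of almost full area in the interior of $\lim\lambda/n$ which is null for $\sigma+\sigma'$. Its $2\delta$-neighbourhood has mass $\omega(\delta)$. Put
$$\mathcal M(c)=\max_{1\le r\le\delta n}r^{-2}\sum_{e\text{ within distance }r\text{ of }c}|\nabla_eD|.$$
The weak maximal inequality shows that, for small $\delta$, the value $\mathcal M(c)$ is as small as we wish at all but an arbitrarily small fraction of the cells over this compact set.

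For two such cells at distance at most $\delta n/C$, use the standard inequality
$$|D(c)-D(c')|\le C|c-c'|\,(\mathcal M(c)+\mathcal M(c')),$$
which follows from the Poincaré inequality on dyadic squares [Haj96]. For larger distances, and for the bound on $|D|$, use (6.3). This proves (b). ∎

### 6.4. Comparison of the functions $B_\beta$

Fix a word $z$ which completes the reduced words of $w$ to sorting networks. By Fact 3.2(a), appending $z$ extends the recording tableau by a fixed filling of the cells outside $\lambda$. Fix $t\in(0,1)$. Let $\beta(T)$ be the peeling which consists of the cells outside $\lambda$, followed by the cells with $T(c)>tn$.

**Corollary 6.4.** *The tableaux of Proposition 6.1 satisfy*
$$\max_Y|B_{\beta(T)}(Y)-B_{\beta(T')}(Y)|=o(n^2).$$

*Proof.* Put $\theta=n-T$ and $\theta'=n-T'$, and write $c=[i(c),j(c)]$. Let $U$ be an optimal set for $B_{\beta(T)}(Y)$, and let $J_c$ be the set attached to the cell $c$ in Lemma 5.1(c). For $c\in U$ put $f(c)=r_{J_c}(j(c))$. Then
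$$1\le f(c)\le r_Y(j(c)),\qquad r_{J_c}(j(c)+1)=f(c)-1.$$
Let $r(j,s)=r_{J_c}(j)$, where $c$ is the last term with $\theta(c)\le s$. This is nonincreasing in $s$.

Fix $\varepsilon>0$. Choose $\alpha<1$ so that both tableaux have fewer than $\varepsilon n^2$ gaps below $2\alpha$. Put $\kappa=\varepsilon\alpha$ and $L=1/(\varepsilon\kappa)$. Choose $\eta\le\varepsilon\kappa\alpha$ so that fewer than $\varepsilon n^2$ cells of $T$ are $(L,\eta L)$-crowded. Discard from $U$ the following cells of $\lambda$.

1. The crowded cells, the exceptional cells of Proposition 6.1(b), and the cells with $tn<T\le(t+\eta)n$.
2. The cells $[i,j]$ such that $\theta'[i-M,j]-\theta'[i,j]<\alpha M$ for some $M\ge1$.
3. The cells $c$ such that, for some $\Delta\ge L$, the function $r(j(c),\cdot)$ drops by more than $\kappa\Delta$ on $[\theta(c),\theta(c)+\eta\Delta]$.

There are $O(\varepsilon n^2)$ cells of the first kind. For the other two kinds, cover the cells on each line $j=\text{const}$ greedily by disjoint witnessing intervals. In case 2, at least half of the gaps in each interval are below $2\alpha$, so there are at most $2\varepsilon n^2$ cells. In case 3 we have $\sum\kappa\Delta\le n$ on each line. So a line has at most $\varepsilon n$ intervals, of total length at most $\varepsilon\alpha n$. All these intervals together contain $O(\varepsilon n^2)$ cells.

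The remaining cells all belong to $\beta(T')$. Take a rising subsequence of them in $\beta(T')$, and let $c,c'$ be consecutive terms. If $c$ precedes $c'$ in $\beta(T)$ too, then $f(c')\le f(c)-1$.

Otherwise both cells lie in $\lambda$. With $\Delta=|c-c'|$ we have $0<\theta(c)-\theta(c')\le\eta\Delta$. Since the cells are not crowded, $\Delta>L$. Therefore
$$f(c')\le r_{J_c}(j(c'))+\kappa\Delta\le f(c)-1+\kappa\Delta .$$

Inside $\lambda$, a step which lowers the left end by $M$ raises $\theta'$ by at least $\alpha M$, because the cells of the second kind were discarded. So the total decrease of the left end is at most $n/\alpha$. In a step whose order is reversed in $\beta(T)$, both ends increase. Hence $\sum\Delta\le2n+n/\alpha\le3n/\alpha$.

It follows that Lemma 5.1(b) holds in $\beta(T')$ with an excess of at most $3\varepsilon n$. Discard also the cells from which the longest rising subsequence has at most $\lceil3\varepsilon n\rceil$ terms. The cells with a given such length have weakly decreasing right ends, hence distinct left ends, so there are at most $n$ of them. Now Lemma 5.1(b) holds exactly. Thus $B_{\beta(T')}(Y)\ge B_{\beta(T)}(Y)-O(\varepsilon n^2)$, and we conclude by symmetry. ∎

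### 6.5. The number of corners

Let $\operatorname{Cor}(T)$ be the integral over $s\in[0,n]$ of the number of removable corners of the diagram $\{T\le s\}$.

**Corollary 6.5.** *The statistic $\operatorname{Cor}$ is concentrated.*

*Proof.* We have $\operatorname{Cor}=\sum_cy_c$, where $y_c$ is the time for which $c$ is a corner. Except at the corners of $\lambda$, it is a minimum of at most two gaps. By Proposition 6.1(a), $\sum\min(y_c,M)$ is concentrated for each $M$. It remains to bound $\sum(y_c-M)_+$.

As $s$ decreases, the diagram $\{T\le s\}$ is a Markov chain. By the hook formula, a corner $c$ is removed at rate $s^{-1}\prod h/(h-1)$. The product runs over the hook lengths of the other cells in its row and column.

Encode the boundary of the diagram by $\xi_k\in\{0,1\}$, so that the cells are the pairs $k<l$ with $\xi_k=1$, $\xi_l=0$ and hook length $l-k$. The rate of the corner $(k,k+1)$ is at least
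$$\frac1n\prod_{d=1}^n\Big(1+\frac1d\Big)^{1+\xi_{k-d}-\xi_{k+1+d}}\ge\exp\sum_{d=1}^n(\xi_{k-d}-\xi_{k+1+d})\log\Big(1+\frac1d\Big).$$
The last sum is a convolution. Its kernel differs from a truncated discrete Hilbert kernel by a sequence of bounded $\ell^1$ norm, so it is uniformly bounded on $\ell^2$. Only $O(n)$ values of $\xi$ are involved. Hence every diagram has at most $Cn/\log^2K$ corners with rate below $1/K$.

Construct the chain from independent standard exponential variables $E_c$, removing $c$ when its accumulated rate reaches $E_c$. Then
$$\sum_c(y_c-M)_+\le\frac{Cn^2}{\log^2K}+\sum_c(KE_c-M)_+ .$$
Take $K$ and then $M$ large. By Cramér's bound, the right side is below $\varepsilon n^2$ outside a negligible event. ∎

## 7. Neighbouring particles

We show that two particles which swap at some time are rarely close to each other, except near that time. For a timed reduced word, let $\operatorname{Far}_{g,L}$ be the following sum over the inversions of $w$: the amount of time for which the two particles are within distance $g$ while their swap is more than $L$ away in time.

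**Proposition 7.1.** *Let $\mathcal E_n$ be a substantial event which prescribes the configuration of the particles at $o(n)$ fixed times. Then for each $g$*
$$\lim_{L\to\infty}\limsup_{n\to\infty}n^{-2}\,\mathbb E\big[\operatorname{Far}_{g,L}\mid\mathcal E_n\big]=0.$$

### 7.1. Descents

Let $\operatorname{Des}$ be the time integral of the number of neighbouring pairs which have already swapped. Cut $[0,n]$ into $J=\lceil n/L\rceil$ windows of length at most $L$. Define $\operatorname{Des}_L\le\operatorname{Des}$ by counting only the pairs which swapped in the current window.

**Lemma 7.2.** *For each $\varepsilon$ and all large $L$, the event $\operatorname{Des}-\operatorname{Des}_L>3\varepsilon n^2$ is negligible.*

*Proof.* A timed word with Demazure product $w$ is a timed reduced word together with ignored letters. These lie in a set of measure $\operatorname{Des}$. Likewise, a set-valued tableau with real entries is the tableau of its minima together with extra entries in a set of measure $\operatorname{Cor}$. So Fact 3.3 says that $\operatorname{Des}$ and $\operatorname{Cor}$ have the same moments, hence the same law.

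By Corollary 6.5, $\operatorname{Des}$ is concentrated. Let $\gamma\le n^2$ be its median, and choose $c>0$ with $\mathbb P(\operatorname{Des}<\gamma-\varepsilon n^2)\le e^{-cn^2}$. Then
$$\mathbb E\,e^{-c\operatorname{Des}}\le2e^{-c(\gamma-\varepsilon n^2)}.\tag{7.1}$$

Let $u$ be any permutation. Start from its final configuration and read a Poisson word of intensity $c$ backwards, using a letter exactly when it undoes an inversion. By the lifting property [BB05, Chapter 2], we reach the identity if and only if the word contains a reduced word of $u$. Hence the probability of containing one is
$$c^{\ell(u)}\int e^{-c\operatorname{Des}}\,d\operatorname{vol},$$
integrated over the timed reduced words of $u$.

Now factor $w$ into $J$ permutations whose lengths add up. If each window contains a reduced word of its factor, then the whole word contains one of $w$. The windows are independent. Summing over the factorizations, we get
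$$\mathbb E\,e^{-c\operatorname{Des}_L}\le\binom{\ell+nJ}{nJ}\,\mathbb E\,e^{-c\operatorname{Des}},$$
because the Lehmer codes of the factors are $nJ$ nonnegative integers with sum $\ell$. The binomial coefficient is $e^{\omega(1/L)n^2}$. By (7.1) and Markov's inequality, the event $\operatorname{Des}_L<\gamma-2\varepsilon n^2$ is negligible for large $L$. So is the event $\operatorname{Des}>\gamma+\varepsilon n^2$. ∎

### 7.2. Proof of Proposition 7.1

Reversal of time replaces $w$ by the vexillary permutation $w^{-1}$. So it suffices to treat swaps which lie in the past.

For $\pi\in\mathfrak S_{g+1}$, consider the points $(x,s)$ such that at time $s$ the labels at the nodes $x,\dots,x+g$ have the relative order $\pi$, and the two outer particles swapped before time $s-L$. Let $N_\pi(L)$ be the expected measure of this set, given $\mathcal E_n$. We prove that $\lim_L\limsup_nn^{-2}N_\pi(L)=0$, by induction first on $g$ and then on the number of inversions of $\pi$. The case $g=1$ follows from Lemma 7.2.

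Let $g\ge2$. The set is empty if $\pi$ is the identity, so choose a descent of $\pi$. Let $y,y'$ be the two neighbouring particles which form it. Given $\varepsilon$, the case $g=1$ provides $L_0$ such that the following hold outside a set of $(x,s)$ of expected measure $O(\varepsilon n^2)$:

- $y$ and $y'$ swapped during $[s-L_0,s]$;
- no letter touches their two nodes during $[s,s+\varepsilon]$;
- $[s-L_0,s+\varepsilon]$ lies in $[0,n]$ and contains none of the prescribed times.

Delete the swap of $y,y'$, and instead swap these two nodes at any time in $(s,s+\varepsilon)$. This *flip* preserves the product and the length, so the new word is reduced and belongs to $\mathcal E_n$. For fixed $(x,s)$, the map
$$(\text{word},\ \text{new time})\mapsto(\text{new word},\ \text{old time})$$
is injective and preserves volume.

If $L>L_0$, the original outer particles still swap before $s-L$. At time $s$ they are now either at distance $g-1$, or at the ends of a pattern with fewer inversions. Thus
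$$N_\pi(L)\le O(\varepsilon n^2)+\frac{L_0}{\varepsilon}\sum_{\pi'}N_{\pi'}(L),$$
where $\pi'$ runs over patterns which come earlier in the induction. Let $n\to\infty$, then $L\to\infty$, and then $\varepsilon\to0$. ∎

## 8. Proof of Theorem 2.2

### 8.1. Sampling from a flow

Let $X,X'$ be paths distributed according to two optimal flows over $\mu$. Couple them so that they have the same endpoints $(A,E)$. Take an infinite independent sample of such pairs, and fix a realization for which the laws of large numbers used below hold.

The ranks of the endpoints of the first $n$ pairs define a permutation $\hat w_n\to\mu$. It is vexillary, because the pattern $2143$ has density zero in $\mu$. We apply Sections 6 and 7 to $\hat w_n$.

Given $0=t_0<\dots<t_J=1$, let $\mathcal E_n$ be the event that, at each time $t_jn$, the particles are ordered as the sampled values of $X_{t_j}$. Two paths change their order at most once, so these configurations factor $\hat w_n$ into permutations $u_j$ whose lengths add up. By Proposition 2.1 and (2.1),
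$$\mathbb P(\mathcal E_n)=\frac{\prod_jV(u_j,(t_j-t_{j-1})n)}{V(\hat w_n,n)}\ge e^{-o(n^2)}.\tag{8.1}$$
The same holds for $X'$.

### 8.2. Absence of atoms

Call a subset of $[0,1]^2$ *decreasing* if $\mu\otimes\mu$-almost every pair of its points is an inversion. The union of two decreasing sets is decreasing. Otherwise they would have subsets of positive measure lying one south-west of the other, and these would produce the pattern $2143$. Hence there is a decreasing set $\mathcal D$ which contains every other one up to a null set. Define measures $\nu_{t,b}$ by
$$\mathbb P\big(A\in da,\ X_t\in db,\ (A,E)\in\mathcal D\big)=\nu_{t,b}(da)\,db,$$
and define $\nu'_{t,b}$ in the same way from $X'$.

**Lemma 8.1.** *For almost all $(t,b)$, the measures $\nu_{t,b}$ and $\nu'_{t,b}$ have no atoms.*

*Proof.* Suppose that $\nu_{t,b}$ has an atom of mass at least $\varepsilon$ on a set of area $\varepsilon$. Use dyadic partitions which are refined so slowly that (8.1) still holds. There are only $o(n^2)$ letters between consecutive prescribed times. So on $\mathcal E_n$ the rescaled positions of the particles are within $o(1)$ of their sampled paths on average, uniformly in time.

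Cut $[0,1]$ into $k$ equal intervals, and then cut the $(t,b)$-square by a fine square grid. By Lebesgue's differentiation theorem, squares of total area at least $\varepsilon/2$ have the following property: for one of the intervals $\Delta$, the average of $\nu_{t,b}(\Delta)$ over the square is at least $\varepsilon/2$.

In such a square, mark the particles with $A\in\Delta$ and $(A,E)\in\mathcal D$. Their average density is at least $\varepsilon/2-o(1)$. Spacings longer than $g=4/\varepsilon$ have density at most $\varepsilon/4$. Hence, over all these squares, consecutive marked particles spend a total time of at least $(\varepsilon^2/8-o(1))n^2$ within distance $g$.

All such pairs are inversions, and there are at most $n^2/k$ of them. Therefore, on $\mathcal E_n$,
$$\operatorname{Far}_{g,L}\ge\big(\varepsilon^2/8-2L/k-o(1)\big)n^2 .$$
Since $k$ is arbitrary, this contradicts Proposition 7.1. ∎

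### 8.3. The two flows agree on their supports

Fix $t\in(0,1)$ and write $M=X_t$, $M'=X'_t$. Put
$$G(a,b)=\mathbb P(A\le a,\ M'\le b)-\mathbb P(A\le a,\ M\le b),$$
and define $\widetilde G$ in the same way with $E$ in place of $A$.

**Lemma 8.2.** *Almost surely $G(A,M)=G(A,M')=\widetilde G(E,M)=\widetilde G(E,M')=0$.*

*Proof.* By exchanging the flows and reversing time, it suffices to treat $G(A,M)$.

Apply (8.1) with the single intermediate time $t$ to both flows. Corollary 6.4 gives tableaux $T,T'$ in the two events such that $|B_{\beta(T)}-B_{\beta(T')}|\le d_n=o(n^2)$. Let $I_b,I'_b$ be their sets from Theorem 1.2. In a sorting network the particle $p$ ends at the node $n+1-p$. So
$$G_n(p,b):=r_{I'_b}(p+1)-r_{I_b}(p+1)=nG(1-p/n,\,b/n)+o(n)$$
uniformly.

By Theorem 1.2, the function
$$W_b(Y)=B_{\beta(T)}(Y)-\operatorname{inv}(I_b^c,Y)=B_{\beta(T)}(Y)-\sum_{p\notin I_b}r_Y(p+1)$$
attains its maximum over all $Y\subseteq[n]$ at $I_b$. The analogous function $W_b'$ for $T'$ attains its maximum at $I'_b$. By (5.2),
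$$\big[W_b(I_b)-W_b(I_b')\big]+\big[W'_b(I'_b)-W'_b(I_b)\big]\le2d_n .$$
So $W_b(I_b')\ge\max W_b-2d_n$. By (5.1), the same bound holds for $Y=I_b\vee I'_b$ and for $Y=I_b\wedge I'_b$.

For either of these sets $Y$ and any $b'$, add the inequalities $W_{b'}(Y)\le W_{b'}(I_{b'})$ and $W_b(I_{b'})\le W_b(Y)+2d_n$. We get
$$\sum_p\big(1_{I_{b'}}(p)-1_{I_b}(p)\big)\big(r_Y(p+1)-r_{I_{b'}}(p+1)\big)\le2d_n .$$
The sets $I_b$ are nested. Take $b'=b+k$ with $Y=I_b\vee I_b'$, and $b'=b-k$ with $Y=I_b\wedge I_b'$. This gives
$$\sum_{p\in I_{b+k}\setminus I_b}G_n(p,b)_+\le2d_n+k^2,\qquad\sum_{p\in I_b\setminus I_{b-k}}G_n(p,b)_-\le2d_n+k^2 .$$

The function $G_n$ is $1$-Lipschitz in $b$. Take $k=\lceil\delta n\rceil$, sum over consecutive bands of this width, and divide by $n^2$. In the limit we obtain $\mathbb E|G(A,M)|=O(\delta)$, and $\delta$ is arbitrary. ∎

**Lemma 8.3.** *Almost surely, $M=M'$ or $(A,E)\in\mathcal D$.*

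*Proof.* Let $p,q$ be independent samples. Write $p\prec q$ if $A_p<A_q$ and $E_p<E_q$. The function $f_b(p)=1_{M'_p\le b}-1_{M_p\le b}$ has mean zero, so
$$G(A_q,b)+\widetilde G(E_q,b)=\mathbb E_p\big[f_b(p)\,(1_{p\prec q}-1_{q\prec p})\big].$$
If $p\prec q$, then $M_p<M_q$ and $M'_p<M'_q$. Therefore at $b=M_q$ the right side equals
$$-\mathbb P_p(p\prec q,\ M'_p>M_q)-\mathbb P_p(q\prec p,\ M'_p\le M_q).$$
By Lemma 8.2 both terms vanish. Hence $p\prec q$ almost surely implies $\max(M_p,M'_p)\le\min(M_q,M'_q)$.

Fix a rational $b$, and consider the event that $b$ lies strictly between $M$ and $M'$. Two samples in this event almost surely form an inversion. So the endpoint pairs for which the event has positive conditional probability form a decreasing set, which lies in $\mathcal D$. ∎

### 8.4. Finishing the proof

Fix $t$ such that the conclusion of Lemma 8.1 holds for almost all $b$. Put $\varsigma_b=\nu_{t,b}+\nu'_{t,b}$ and $F_b(a)=(\nu'_{t,b}-\nu_{t,b})([0,a])$. Then $F_b$ is continuous, and Lemma 8.3 gives
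$$G(a,b)=\int_0^bF_y(a)\,dy.$$
By Lemma 8.2, for almost all $b$ the atomless measure $\varsigma_b$ is carried by the zeros of $G(\cdot,b)$.

For a rational interval $\Delta$ and an integer $k\ge1$, let $Z_{\Delta,k}$ be the set of $b$ such that
$$|G(a,b')-G(a,b)|\ge|b'-b|/k\qquad\text{whenever }a\in\Delta,\ |b'-b|\le1/k .$$
Let $Z$ be a part of this set with diameter at most $1/k$. If $(a,b)$ and $(a',b')$ are zeros of $G$ in $\Delta\times Z$, then
$$|b-b'|\le k|G(a,b')|\le k|a-a'|.$$
So these zeros lie on the graph of a Lipschitz function of $a$. Almost every level set of such a function is finite. Hence $\varsigma_b(\Delta)=0$ for almost all $b\in Z_{\Delta,k}$.

Almost every $b$ is a Lebesgue point of the map $b\mapsto F_b\in C[0,1]$. If $b$ is such a point and $F_b(a)\ne0$, then $b\in Z_{\Delta,k}$ for some $k$ and some neighbourhood $\Delta$ of $a$. Thus, for almost all $b$, the continuous function $F_b$ is locally constant wherever it is nonzero. Since $F_b(0)=0$, it vanishes, and so $G=0$.

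We have shown that $(X_0,X_t)$ and $(X'_0,X'_t)$ have the same law for almost all $t$. By continuity this holds for all $t$. The following lemma completes the proof. ∎

**Lemma 8.4.** *Every flow has the representation $(q_t(A,\Psi))$ from Theorem 1.1. In particular, it is determined by the laws $\mu_{0,t}$.*

The proof is given in Section 9.2.

## 9. Proof of Theorem 1.1

### 9.1. Limits of substantial events are optimal flows

Let $\mathcal A_n$ be any substantial set of timed reduced words of $w_n$, shrunk so that (T1) and (T2) hold.

Suppose that a particle makes at least $\varepsilon n$ moves within time $\delta n$. Then at least $\varepsilon n/2-1$ of these moves are $(1,2\delta/\varepsilon)$-crowded. By (T1), for small $\delta$ there are at most $\varepsilon n$ such particles. Together with (T2), this shows that the measures $\Xi_n$ on $\mathcal A_n$ form a relatively compact family. Shrink so that they converge to a measure $\Xi$.

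Paths which change their order twice still do so after a small perturbation. Hence $\Xi$ is a flow over $\mu$.

Fix $0=t_0<\dots<t_J=1$. There are at most $(n!)^J=e^{o(n^2)}$ possible sequences of configurations at the times $t_jn$. So one of them occurs on a substantial subset of $\mathcal A_n$. Its factors $u_j$ satisfy
$$\prod_jV(u_j,(t_j-t_{j-1})n)\ge e^{-o(n^2)}V(w_n,n),$$
and by (T2) they converge to the permutons $\mu_{t_{j-1},t_j}$ of $\Xi$. By Proposition 2.1, $\Xi$ is optimal.

Taking for $\mathcal A_n$ the whole space, we see that an optimal flow $\Xi_\mu$ exists. It is unique by Theorem 2.2. If the event $d(\Xi_n,\Xi_\mu)>\varepsilon$ were not negligible, it would be substantial along a subsequence and would produce a second optimal flow. This proves the first assertion of Theorem 1.1. The second assertion is Lemma 8.4.

### 9.2. The meridians. Proof of Lemma 8.4

Let $X$ be distributed according to any flow. For $s<t$ consider the events $H=\{X_s\le b\}$ and $H'=\{X_t\le b'\}$. Take two independent paths, the first in $H\setminus H'$ and the second in $H'\setminus H$. The first is below the second at time $s$ and above it at time $t$. They change their order only once, so the first path does not start above the second.

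Hence a threshold separates the starting points of these two kinds of paths. So, given $X_0$, almost surely one of the events $H\setminus H'$ and $H'\setminus H$ is null. It follows that for finitely many events $H_i$ of this form
$$\mathbb P\Big(\bigcap_iH_i\ \Big|\ X_0\Big)=\min_i\mathbb P(H_i\mid X_0).$$
This is the conditional joint distribution function of the variables $q_t(X_0,\Psi)$. ∎
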